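\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\head}[1]{\smallskip\noindent\textbf{#1}}

\title{Deterministic Rounding of Dynamic Fractional Matchings\\ in Constant Worst-Case Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhattacharya and Kiss [ICALP'21] deterministically maintain a sparsifier of a dynamic fractional matching, with arboricity, amortized recourse and amortized update time $O(\log^2 n)$. We reduce all three quantities to $O(1)$. Our bounds hold in general graphs, in the worst case, and with maximum degree in place of arboricity. For accuracy $\delta$, the degree is $O(1/\delta)$ and the update time is $O(\delta^{-1}\log^2\delta^{-1})$.

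The same techniques round any dynamic point of the matching polytope to an integral matching, deterministically and with a loss of a factor $1-\delta$. The worst-case update time is (1) $O(\delta^{-1}\log^2\delta^{-1})$ in bipartite graphs, (2) $O(\delta^{-4})$ in general graphs, and (3) $\delta^{-O(1)}$ in general graphs with polynomially bounded edge profits. We also obtain a deterministic fully dynamic $(2+\delta)$-approximate matching algorithm for general graphs with constant amortized update time.
\end{abstract}

\section{Introduction}

A dynamic matching algorithm has to keep a large matching in an $n$-node graph $G=(V,E)$ while edges are inserted and deleted. Many such algorithms have three parts. The first maintains a fractional matching $w$. The second uses $w$ to maintain a sparse subgraph $S$, called a \emph{matching-sparsifier}, that still contains a large matching. The third maintains a near-maximum matching of $S$.

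For ratio $2+\delta$, the first part can be done deterministically in constant amortized time~\cite{BKu19}. The third takes constant time if $S$ has constant degree~\cite{GP13}. The second part is thus the bottleneck. After the randomized schemes of~\cite{ACCSW18,Wajc20}, Bhattacharya and Kiss~\cite{BK21} gave a deterministic sparsifier whose arboricity, amortized recourse and amortized update time are $O(\log^2 n)$ for constant $\delta$. Later work extended this in three directions.

\head{Worst-case time:} Kiss~\cite{Kiss22} de-amortized the approach, obtaining a $(2+\delta)$-approximate matching in $O(\log^7 n)$ worst-case time for constant $\delta$.

\head{Faster rounding:} Bhattacharya, Kiss, Sidford and Wajc~\cite{BKSW24} round bipartite fractional matchings deterministically in $\tilde O(\delta^{-1}\log n)$ amortized time, where $\tilde O$ hides powers of $\log\delta^{-1}$. They also maintain a $(2+\delta)$-approximate matching in general graphs deterministically in $\tilde O(\delta^{-3}\log n)$ amortized time, and they show that rounding needs $\Omega(1/\delta)$ recourse.

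\head{General graphs and profits:} Chen, Sidford and Tu~\cite{CST25} deterministically round points of the matching polytope of a general graph in $\delta^{-4}\,\mathrm{polylog}(n)$ amortized time. Bernstein et al.~\cite{BCDLST25} handle edge profits in $\delta^{-8}\,\mathrm{polylog}(n)$ amortized time. (We reserve the word ``weight'' for the fractional values.)

\smallskip
All these update times grow with $n$. We show that neither this growth nor amortization is needed for rounding, in any of these settings. Below, $\mu(\cdot)$ is the size of a maximum matching, and $\size(w)=\sum_e w(e)$. The accuracy $\delta$ is sufficiently small but need not be constant.

\begin{theorem}\label{th:main}
Let $w$ be a fractional matching in a graph $G$, where each update inserts an edge, deletes an edge, or resets the weight of an edge. A deterministic algorithm maintains a subgraph $S\subseteq\supp(w)$ with the following properties.
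\begin{enumerate}
\item $S$ carries a fractional matching $h$ with $\size(w)\le(1+\delta)\size(h)$.
\item Whenever $w$ is $(\delta,\delta)$-approximately maximal, $\mu(G)\le(2+O(\delta))\,\mu(S)$.
\item $S$ has maximum degree $O(1/\delta)$.
\item Every single update changes $O(\delta^{-1}\log^2\delta^{-1})$ edges of $S$.
\item The worst-case update time is $O(\delta^{-1}\log^2\delta^{-1})$.
\end{enumerate}
Alternatively, the bounds in (4) and (5) can be made $O(1/\delta)$, with maximum degree $\delta^{-O(1)}$.
\end{theorem}

For constant $\delta$, which is the setting of the main theorem of~\cite{BK21}, the bounds in (3)--(5) are $O(1)$ and hence asymptotically optimal.

\head{Implications for integral matchings:} The machinery behind Theorem~\ref{th:main} also rounds $w$ all the way. The matching is maintained explicitly, so the update time bounds its recourse.

\begin{theorem}\label{th:round}
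Suppose that $w$ always lies in the matching polytope of $G$, which is automatic if $G$ is bipartite. We can deterministically maintain a matching $M\subseteq\supp(w)$ with:
\begin{enumerate}
\item $|M|\ge(1-\delta)\size(w)$, in $O(\delta^{-1}\log^2\delta^{-1})$ worst-case time, if $G$ is bipartite;
\item $|M|\ge(1-\delta)\size(w)$, in $O(\delta^{-4})$ worst-case time, for general $G$;
\item $\sum_{e\in M}c(e)\ge(1-\delta)\sum_e c(e)w(e)$, in $\delta^{-O(1)}$ worst-case time, for general $G$ with integer profits $1\le c(e)\le n^{O(1)}$.
\end{enumerate}
\end{theorem}

For constant $\delta$, the deterministic algorithm of~\cite{BKu19} maintains a $(\delta,\delta)$-approximately maximal fractional matching in $O(1)$ amortized time (see also~\cite{BK21,BKSW24}). The deterministic algorithm of~\cite{GP13} maintains a $(1+\delta)$-approximate matching in $O(\Delta/\delta^2)$ worst-case time in graphs of maximum degree $\Delta$. Placing Theorem~\ref{th:main} between the two and rescaling $\delta$ gives the following.

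\begin{corollary}\label{cor:two}
For every constant $\delta>0$, a $(2+\delta)$-approximate maximum matching in a fully dynamic general graph can be maintained deterministically in $O(1)$ amortized update time.
\end{corollary}

\head{Perspective:} The amortization in Corollary~\ref{cor:two} comes only from the fractional algorithm. Our hidden constants are large, and we rely on table lookup in the word RAM. As a function of $\delta$, Theorem~\ref{th:round}(1) is a factor $\log^2\delta^{-1}$ above the lower bound of~\cite{BKSW24}. We do not know how to close this gap deterministically. With randomization it does close, by adapting the random walk of Goel, Kapralov and Khanna~\cite{GKK13}.

\begin{theorem}\label{th:random}
In bipartite graphs, a Las Vegas algorithm maintains a matching $M\subseteq\supp(w)$ with $|M|\ge(1-\delta)\size(w)$ in expected time $O(1/\delta)$ for each update, even if the adversary sees all past random bits.
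\end{theorem}

Against such an adversary, the bound in~\cite{BKSW24} is $\tilde O(\delta^{-1}(\log\log n)^2)$.

\head{Our Techniques:} We build a deterministic \emph{sampler}. It stores edge probabilities and returns, on request, an edge set whose degrees are close to their expectations, up to an additive \emph{slack}. The degree-splitting hierarchies of~\cite{BK21,BKSW24} do this with $\Theta(\log n)$ levels, and each level costs time. Two ideas let us avoid this.

First, we split a graph into any number of balanced parts in \emph{linear} time (Section~\ref{sec:static}). We group the edges into cells so that there are few node--cell incidences, and then assign whole cells to parts. An adversary must make many deletions to damage all the parts, as with the multiple sparsifiers of~\cite{Wajc20,BKSW24}. This gives a sampler with constant update time and polylogarithmic slack (Sections~\ref{sec:uniform} and~\ref{sec:first}).

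Second, suppose that all probabilities are multiples of $1/k$, for $k$ a small power of $\log n$. We give the edges short labels, maintain them in constant time, and sample labels instead of edges. A good set of labels can be found without reading the graph. This tool divides the slack by $k$, so a constant number of applications removes $n$ from the slack (Sections~\ref{sec:chain}--\ref{sec:together}).

Theorem~\ref{th:main} is proved in Section~\ref{sec:main}, and Theorems~\ref{th:round} and~\ref{th:random} in the appendix.

\section{Notations and Preliminaries}\label{sec:prelim}

\head{Model:} We use a word RAM with $\Theta(\log n)$-bit words, polynomial space, and $O(n)$ preprocessing time for lookup tables. The graph is initially empty. Weights are multiples of $2^{-O(\log n)}$. Accuracy parameters are powers of $1/2$ and are at least $n^{-O(1)}$. Logarithms are binary.

By lazy initialization~\cite[Exercise 2.12]{AHU74}, a region of memory can be reset in constant time. Edge sets are lists with an $n\times n$ array of pointers, so they support insertion, deletion and membership in constant time. We can take a \emph{snapshot} of a region in constant time: we reset an auxiliary array, and from then on we save each cell there when it is first overwritten. This slows down writes to that region by a constant factor.

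\head{Weight-functions:} A weight-function $p$ assigns nonnegative numbers to pairs of nodes, and $\supp(p)$ is the set of pairs with positive weight. An update changes one of these numbers. An edge set is identified with its indicator function. We write $p(v)$ for the total weight of the edges at $v$, so a fractional matching has $p(v)\le1$ for all $v\in V$. We add a virtual node $*$ that is incident on every edge, so that $p(*)=\size(p)$. Adapting a distance from~\cite{BKSW24}, for a slack $\sigma\ge0$ we put
\[
\dist_\sigma(p,q)=\sum_{v\in V\cup\{*\}}\bigl(|p(v)-q(v)|-\sigma\bigr)^+ .
\]
This depends only on $p-q$, and $\dist_{\lambda\sigma}(\lambda p,\lambda q)=\lambda\dist_\sigma(p,q)$ for $\lambda>0$. Moreover,
\[
\dist_{\sigma+\sigma'}(p+p',q+q')\le\dist_\sigma(p,q)+\dist_{\sigma'}(p',q').
\]
In particular, the triangle inequality holds if we add the slacks. Changing one weight by $x$ changes a distance by at most $3|x|$. We use these facts without further comment.

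\begin{definition}
A \emph{$(\sigma,\eta)$-sampler} is a deterministic data structure for a dynamic weight-function $p$ with values in $[0,1]$. A query takes $O(1+\size(p))$ time, writes only to scratch memory, and returns a set $F\subseteq\supp(p)$ with
\[
|F|\le(1+\eta)\size(p),\qquad \dist_\sigma(p,F)\le\eta\size(p).
\]
A sampler \emph{of resolution $k$} need only handle weights that are multiples of $1/k$.
\end{definition}

The constant in the query time will always be absolute. The update time of a sampler is worst-case, and it includes the cost of supporting one snapshot of the memory that its query reads.

\begin{observation}\label{ob:stale}
Let $\eta_1,\eta\le1$. Suppose that a $(\sigma,\eta_1)$-sampler answered a query $t\le\eta\size(p)$ updates ago, where $p$ is the current function. Let $F$ be that answer without the edges touched by these updates. Then $F\subseteq\supp(p)$, $|F|\le(1+\eta_1+2\eta)\size(p)$, and $\dist_\sigma(p,F)\le(\eta_1+7\eta)\size(p)$.
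\end{observation}
\begin{proof}
At the time of the query, the size was at most $(1+\eta)\size(p)$. Each update changes one weight of $p$ and at most one edge of $F$, so it adds at most $6$ to the distance.
\end{proof}

\head{Matchings:} The matching polytope is the convex hull of the matchings. By Edmonds' theorem~\cite{Edm65}, it consists of the fractional matchings that put weight at most $t$ inside every set of $2t+1$ nodes, for all $t\ge1$.

\begin{definition}[\cite{ACCSW18,BK21}]
Given a fractional matching $w$, call a node $v$ \emph{critical} if $w(v)\ge1-\delta$ and all edges at $v$ have weight less than $\delta$. Then $w$ is \emph{$(\delta,\delta)$-approximately maximal} if every edge of $G$ of weight less than $\delta$ has a critical endpoint.
\end{definition}

\begin{lemma}[Degree-split; see {\cite[Section 2]{BKSW24}}]\label{lm:split}
A multigraph with $m$ edges and multiplicities at most two can be partitioned in $O(m)$ time into two simple graphs with $\lceil m/2\rceil$ and $\lfloor m/2\rfloor$ edges. In each of them, a node of original degree $d$ has degree in $[d/2-1,d/2+1]$. If the multigraph is bipartite, this degree is $\lfloor d/2\rfloor$ or $\lceil d/2\rceil$.
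\end{lemma}

\head{Background jobs:} Our worst-case bounds use the following form of global rebuilding~\cite{Ove83,GP13}.

\begin{lemma}\label{lm:refresh}
Let $s\ge0$ be a maintained quantity that starts at $0$ and changes by at most $1$ per update. Let $\tau\ge1\ge\eta$. Suppose that a job reads a snapshot and, in $O(\tau(1+s))$ time, writes an output from which any edge can be removed in constant time. With $O(\tau/\eta)$ extra worst-case time per update, we can always hold an output whose snapshot is at most $\eta s$ updates old, and from which all edges touched by these updates have been removed.
\end{lemma}
\begin{proof}
We use an active buffer and an idle buffer, and we work in phases. After the first update of a phase we take a snapshot and set $T=\lfloor\eta s/5\rfloor$. The phase consists of this update and the next $T$. During the phase we run the job, writing to the idle buffer, and then remove the edges touched since the snapshot, which wait in a queue. Since $(1+s)/(T+1)=O(1/\eta)$, time $O(\tau/\eta)$ per update suffices to finish by the end of the phase. The two buffers then exchange roles.

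Consider two consecutive phases with parameters $T$ and $T'$, and let $\bar s$ be the larger value of $s$ at their two snapshots. While the output of the first phase is active, its age is at most $T+T'\le2\eta\bar s/5$. If the age is positive, then $\eta\bar s/5\ge1$. The current value of $s$ is then at least $\bar s-(T+T'+1)\ge2\bar s/5$, so the age is at most $\eta s$.
\end{proof}

Note that $1+s$ changes by at most a constant factor during a phase. So a job can also afford to erase the old contents of the idle buffer one edge at a time.

\section{Static Algorithm for Decomposing a Uniform Weight-Function}\label{sec:static}

Let $\ell$ be the smallest power of two with $\ell\ge2\log n+2$. Set $K=\ell^2$ and $d=K/\eta^2$.

\begin{lemma}\label{lm:color}
Let $k$ be a power of two, and let $H$ be a $kd$-regular bipartite multigraph with $1\le m\le n^2$ edges. In $O(m)$ time we can color all but $\eta m$ edges with $k$ colors, so that every node has at most $d$ edges of each color.
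\end{lemma}

Each side of $H$ has $N=m/(kd)$ nodes. Number the left nodes $0,\dots,N-1$.

\head{Forming the cells:} At each left node, divide the edges into $kd/K$ numbered \emph{blocks} of $K$ edges. For each right node $v$ and block number $i$, form the list of edges at $v$ with block number $i$, sorted by left endpoint. Process this list recursively, starting with the interval $I=[0,2^{\lceil\log N\rceil})$. If more than $K$ edges of the list have their left endpoint in $I$, we \emph{split}: we recurse on the two halves of $I$. Otherwise these edges form a \emph{piece}, and we put them in the \emph{cell} $(i,I)$. An interval of length one is never split, because a block has only $K$ edges. Different right nodes may contribute pieces to the same cell.

\begin{claim}\label{cl:cells}
Every node has at most $K$ edges in each cell. There are at most $3\ell m/K$ pairs $(v,C)$ such that the node $v$ has an edge in the cell $C$. The cells and their degree vectors can be computed in $O(m)$ time.
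\end{claim}
\begin{proof}
Within a cell, the edges at a left node lie in one block, and those at a right node form one piece. This gives the first statement.

There are $m/K$ blocks. A left node lies in at most $\ell$ of the intervals, so each block meets at most $\ell$ cells. Hence the left nodes account for at most $\ell m/K$ pairs. The splits at any one depth, over all lists, involve disjoint sets of more than $K$ edges. So there are at most $\ell m/K$ splits. Since there are $m/K$ lists, there are at most $2\ell m/K$ pieces, and this bounds the pairs for the right nodes.

One scan of the left nodes produces all the sorted lists, which we store as arrays. Each split is a binary search and takes $O(\ell)$ time, for a total of $O(\ell^2m/K)=O(m)$. We collect the pieces in an array indexed by the $O(m/K)$ pairs $(i,I)$. A final scan of each cell gives the nonzero entries of its degree vector.
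\end{proof}

\head{Coloring the cells:} We use greedy vector balancing on a complete binary tree whose leaves are the $k$ colors. Each internal tree vertex $x$ stores a vector $b_x$, indexed by the nodes of $H$ and initially zero. These vectors occupy $O(Nk)=O(m)$ words. The cells are sent from the root to a leaf, one after another. When a cell $C$ with degree vector $\deg_C$ reaches $x$, we do the following.
\begin{itemize}
\item If $\langle b_x,\deg_C\rangle\le0$, send $C$ to the first child and add $\deg_C$ to $b_x$.
\item Otherwise, send $C$ to the second child and subtract $\deg_C$ from $b_x$.
\end{itemize}
All edges of $C$ receive the color of the leaf that it reaches.

\begin{proof}[Proof of Lemma~\ref{lm:color}]
Each pair $(v,C)$ of Claim~\ref{cl:cells} costs $O(1+\log k)=O(\ell)$ time, so the coloring takes $O(m)$ time.

A visit of $C$ to $x$ increases $\|b_x\|_2^2$ by at most $\|\deg_C\|_2^2$. So on each level of the tree, the sum of $\|b_x\|_2^2$ is at most $\sum_C\|\deg_C\|_2^2\le2Km$. Let $k_x$ be the number of leaves below $x$, and let $d_j(v)$ be the number of edges of color $j$ at $v$. The vector $(d_j(v))_j$ has mean $d$. Its coefficient at $x$ in the orthonormal Haar basis is $b_x(v)/\sqrt{k_x}$. Hence
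\[
\sum_{v,j}(d_j(v)-d)^2=\sum_x\frac{\|b_x\|_2^2}{k_x}\le2Km\sum_{i\ge1}2^{-i}=2Km.
\]
The sum on the left has $2m/d$ terms. By Cauchy--Schwarz, $\sum_{v,j}|d_j(v)-d|\le2m\sqrt{K/d}=2\eta m$. The positive deviations make up half of this sum. Uncoloring the surplus edges at every node therefore uncolors at most $\eta m$ edges.
\end{proof}

We next pass to graphs that need be neither regular nor bipartite.

\begin{lemma}\label{lm:static}
Let $\lambda=a/k$, where $k$ is a power of two and $1\le a\le k$ is an integer. Let $A$ be an edge set with $|A|\ge kd$, and put $m=kd\lfloor|A|/(kd)\rfloor$. In $O(|A|)$ time we can find $q=\lfloor k/a\rfloor$ disjoint sets $F_1,\dots,F_q\subseteq A$ such that:
\begin{enumerate}
\item $|F_j|\le\lambda m$ for all $j$, and $\sum_j(\lambda m-|F_j|)\le\eta m$;
\item every subset $F$ of any $F_j$ satisfies $\dist_{5ad}(\lambda A,F)\le3(\lambda m-|F|)$.
\end{enumerate}
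\end{lemma}
\begin{proof}
Keep a set $A'$ of $m$ edges of $A$, and orient them arbitrarily. List them so that edges with the same tail are consecutive, and cut the list into \emph{groups} of $kd$ edges. Do the same for the heads. Each edge joins its tail group to its head group, which defines a $kd$-regular bipartite multigraph. Apply Lemma~\ref{lm:color}, and let each $F_j$ be the union of its own $a$ color classes. Every color class has at most $m/k$ edges, and the shortfalls from $m/k$ add up to at most $\eta m$. This gives part (1).

For part (2), each group $Q$ has a nonnegative deficit $ad-|F\cap Q|$. In each of the two lists, the deficits add up to $\lambda m-|F|$. The edges of a node $v\in V$ form one interval in each list. A group contained in this interval contributes minus its deficit to $F(v)-\lambda A'(v)$. At most two other groups meet the interval, and each contributes a number in $[-ad,ad]$. Including the node $*$, we get $\dist_{4ad}(\lambda A',F)\le3(\lambda m-|F|)$. Finally, $\lambda|A\setminus A'|<ad$.
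\end{proof}

\section{Dynamically Sampling a Uniform Weight-Function}\label{sec:uniform}

\begin{lemma}\label{lm:uniform}
Fix $\lambda=a/k$ as in Lemma~\ref{lm:static}. We can maintain a dynamic edge set $A$ in $O(1/\eta)$ worst-case time per update, so that a query returns in $O(1+\lambda|A|)$ time a set $F\subseteq A$ with
\[
|F|\le(1+\eta)\lambda|A|,\qquad \dist_{5ad}(\lambda A,F)\le21\eta\lambda|A|.
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lm:refresh} with $s=|A|$, using Lemma~\ref{lm:static} as the job. The job also puts the sets $F_j$ in buckets by cardinality. Removing an edge moves at most one set down by one bucket, so we can track a largest set in constant time. A query returns this set $F$.

Let $A_0$ be the snapshot and $t\le\eta|A|$ its age. Then $m\le|A_0|\le(1+\eta)|A|$, which gives the bound on $|F|$. After the removals, $\sum_j(\lambda m-|F_j|)\le\eta m+t\le3\eta|A|$. As $q\ge1/(2\lambda)$, the largest set has $\lambda m-|F|\le6\eta\lambda|A|$. Thus $\dist_{5ad}(\lambda A_0,F)\le18\eta\lambda|A|$.

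If $|A_0|<kd$, the job outputs the empty set instead, and this last distance is zero. In both cases, replacing $A_0$ by $A$ adds at most $3\lambda t\le3\eta\lambda|A|$.
\end{proof}

\section{Dynamically Sampling an Arbitrary Weight-Function}

This section proves our main technical result.

\begin{theorem}\label{th:sampler}
There is an $(\eta^{-O(1)},\eta)$-sampler with update time $O(1/\eta)$, and a $(3,\eta)$-sampler with update time $O(\eta^{-1}\log^2\eta^{-1})$.
\end{theorem}

\subsection{A Sampler with Polylogarithmic Slack}\label{sec:first}

\begin{lemma}\label{lm:first}
There is an $(O(\eta^{-4}\log^3n),\eta)$-sampler with update time $O(1/\eta)$.
\end{lemma}
\begin{proof}
Ignore the edges with $p(e)<n^{-2}$. Their total weight is at most $1$, which we add to the slack. Round every other weight down to its leading $1+\log(1/\eta)$ binary digits. This contributes at most $3\eta\size(p)$ to the distance. There are $O(\eta^{-1}\log n)$ possible rounded values. Each has the form $\lambda=a/k\le1$, where $k$ is a power of two and $a<2/\eta$.

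Run Lemma~\ref{lm:uniform} on the set $A_\lambda$ of edges with rounded value $\lambda$, for every $\lambda$. An update affects at most two of these sets. We also keep a list of the values with $\lambda|A_\lambda|\ge1$. A query returns the union of the answers for the listed values, in $O(1+\size(p))$ time. Each listed value needs slack $5ad=O(\eta^{-3}\log^2n)$, and each unlisted value needs slack at most $1$. Summing gives the stated slack and error $24\eta$. Now rescale $\eta$.
\end{proof}

\subsection{Reducing the Slack}\label{sec:chain}

\begin{lemma}\label{lm:chain}
Let $\eta_1,\eta\le1$, and let $k$ be a power of two. Let $\mathcal A$ be a $(\sigma_1,\eta_1)$-sampler with update time $U$. Let $\mathcal B$ be a $(\sigma_2,\eta)$-sampler of resolution $k$ with update time $O(1)$. Then there is a $(\sigma_2+\sigma_1/k,\ \eta_1+11\eta)$-sampler with update time $U+O(1/\eta)$.
\end{lemma}
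\begin{proof}
Write $kp=\lfloor kp\rfloor+r$, where the floor is taken on each edge. One update to $p$ causes at most one update to $r$. Run $\mathcal A$ on $r$. Apply Lemma~\ref{lm:refresh} with $s=\size(r)$ to keep a recent answer $F$ of $\mathcal A$, and put
\[
y=(\lfloor kp\rfloor+F)/k.
\]
Since $F\subseteq\supp(r)$, the values of $y$ are multiples of $1/k$ in $[0,1]$, and $\supp(y)\subseteq\supp(p)$.

With each of the two buffers we keep a copy of $\mathcal B$ that stores the corresponding function $y$. In the idle copy, weights are capped at $1$. Changes to $\lfloor kp\rfloor$ are sent to both copies immediately. The job replaces the set in the idle buffer one edge at a time, at constant cost per edge. Hence the extra update time is $O(1/\eta)$.

To answer a query, we query the active copy of $\mathcal B$. We have $y-p=(F-r)/k$ and $\size(r)\le k\size(p)$. So Observation~\ref{ob:stale} gives
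\[
\dist_{\sigma_1/k}(p,y)\le(\eta_1+7\eta)\size(p),\qquad
\size(y)\le(1+\eta_1+2\eta)\size(p)\le4\size(p).
\]
Passing from $y$ to the answer of $\mathcal B$ adds $\sigma_2$ to the slack. It adds at most $\eta\size(y)\le4\eta\size(p)$ to the distance and to the size.

The new query does not read the memory of $\mathcal A$. Therefore neither its constant factor nor the cost of snapshots compounds when the lemma is applied repeatedly.
\end{proof}

\subsection{A Sampler of Small Resolution}

From here to the end of this section, $k$ is the largest power of two with $k^{40}\le\log n$.

\begin{lemma}\label{lm:labels}
If $k\ge32/\eta$, there is an $(O(1/\eta),\eta)$-sampler of resolution $k$ with update time $O(1)$.
\end{lemma}
\begin{proof}
Put $\epsilon=\eta/32\ge1/k$ and $D=k^3$. Let $m=|\supp(p)|$, so that $m\le k\size(p)$.

\head{The data structure:} Every node of $V\cup\{*\}$ stores its incident edges of $\supp(p)$ contiguously in an array. When an edge is deleted, the last edge moves into its place. The array is cut into consecutive \emph{groups} of $D$ positions, so at most one nonempty group of each node is not full. The \emph{port} of an edge at a node is its position modulo $D$.

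The \emph{label} of an edge $(u,v)$ with $u<v$ consists of its ports at $u$, $v$ and $*$, together with its weight. (Pairs of ports are used as colors in Kuhn's defective edge coloring~\cite{Kuhn09}.) There are $\Lambda=kD^3=k^{10}$ labels, and we keep the list of edges of each label. The edges in a group of $v$ have distinct ports at $v$, and a label leaves at most two possibilities for that port. Hence each label occurs at most twice in a group.

The \emph{record} of a nonempty group lists the label, or a blank, at each of its positions. It takes at most $D^2=k^6$ bits. We store all records contiguously, packing $B=k\Lambda^3=k^{31}$ records into each word. This uses at most $k^{37}\le(\log n)/2$ bits per word. When a group becomes empty, the last record moves into its place. An update changes the labels of $O(1)$ edges, and each edge occurs in three records. So an update takes constant time.

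\head{Choosing the labels:} Let $\pi_\alpha$ be the weight in the label $\alpha$, and let $m_Q(\alpha)\le2$ be the number of occurrences of $\alpha$ in the group $Q$. For $x\in\{0,1\}^\Lambda$, let $F_x$ consist of the edges whose label $\alpha$ has $x_\alpha=1$. Put $\xi_Q=|F_x\cap Q|-\sum_{e\in Q}p(e)$. Then
\[
\sum_Q\xi_Q^2=\sum_{\alpha,\alpha'}\Gamma_{\alpha\alpha'}(x_\alpha-\pi_\alpha)(x_{\alpha'}-\pi_{\alpha'}),
\qquad\text{where }\Gamma_{\alpha\alpha'}=\sum_Q m_Q(\alpha)m_Q(\alpha').
\]
If the $x_\alpha$ are independent with means $\pi_\alpha$, the expectation of this sum is at most
\[
\sum_\alpha\Gamma_{\alpha\alpha}\pi_\alpha\le2\sum_{Q,\alpha}m_Q(\alpha)\pi_\alpha=6\size(p).
\]
Given $\Gamma$, the method of conditional expectations finds in $O(\Lambda^3)$ time an $x$ with $\sum_Q\xi_Q^2\le6\size(p)$. We list the chosen labels that actually occur. The query outputs their edges, stopping early if it reaches $\lfloor\size(p)\rfloor$ edges.

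\head{Accuracy:} There are at most $3m/D\le3\size(p)/k^2$ full groups. By Cauchy--Schwarz, their values $|\xi_Q|$ add up to at most $\sqrt{18}\,\epsilon\size(p)$. For the one remaining group of each node, use $(|\xi|-1/\epsilon)^+\le\epsilon\xi^2/4$. Together these give
\[
\dist_{1/\epsilon}(p,F_x)\le(\sqrt{18}+3/2)\,\epsilon\size(p)\le6\epsilon\size(p).
\]
By the term for $*$, stopping early omits at most $1/\epsilon+1+6\epsilon\size(p)$ edges. We absorb the first $1/\epsilon+1$ of them in the slack, and the others add at most $18\epsilon\size(p)$ to the distance. The output thus has slack $O(1/\epsilon)$ and error $24\epsilon\le\eta$.

\head{Query time:} We precompute two tables, indexed by the contents of a word. The first gives the contribution of the word to $\Gamma$. The second gives the list of chosen labels when this word is the only one. Each table has at most $\sqrt n$ entries, and each entry takes polylogarithmic time to compute.

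If there are at most $B$ nonempty groups, the second table gives a pointer to the list in constant time. Otherwise there are at most $6m/B$ words, since there are at most $3m$ nonempty groups. We then compute $\Gamma$ from the first table and find $x$, in total time $O(\Lambda^3m/B)=O(m/k)=O(\size(p))$. Every listed label has an edge, so producing the output takes $O(1+\size(p))$ time.
\end{proof}

\subsection{Proof of Theorem~\ref{th:sampler}}\label{sec:together}

Let $\epsilon=\eta/2^{12}$. Start with the sampler of Lemma~\ref{lm:first} with error $\epsilon$. Since $\log n<(2k)^{40}$, its slack is $O(\epsilon^{-4}k^{120})$. If $k<32/\epsilon$, this is already $\eta^{-O(1)}$. Otherwise it is $O(k^{124})$. We then apply Lemma~\ref{lm:chain} $124$ times with parameter $\epsilon$, taking $\mathcal B$ from Lemma~\ref{lm:labels}. The slack becomes $O(1/\epsilon)$, the error is at most $(1+11\cdot124)\epsilon\le\eta/2$, and the update time is $O(1/\eta)$. This gives the first sampler.

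Lemma~\ref{lm:split} yields a $(1,0)$-sampler of resolution $2$ with constant update time. Its query returns the edges of weight $1$, together with the smaller half of a degree-split of the edges of weight $1/2$. With this sampler as $\mathcal B$, Lemma~\ref{lm:chain} changes the slack from $\sigma$ to $1+\sigma/2$. Starting from the first sampler, $L=O(\log\eta^{-1})$ applications bring the slack down to $3$. We use parameter $\Theta(\eta/L)$ in each, so that they add at most $\eta/2$ to the error. The update time is $O(L^2/\eta)$. \qed

\section{Dynamically Sparsifying a Fractional Matching}\label{sec:main}

Take either sampler of Theorem~\ref{th:sampler} with $\eta=\delta/64$. Let $\sigma$ be its slack, rounded up to an integer, and let $U$ be its bound on the update time.

\begin{lemma}\label{lm:sparse}
Let $\beta\le1/\sigma$ be a power of $1/2$. Given a dynamic fractional matching $w$, we can maintain $S\subseteq\supp(w)$ explicitly, in $O(U)$ worst-case time, such that:
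\begin{enumerate}
\item $S$ contains every edge with $w(e)\ge\beta$, and it is nonempty if $w\ne0$. It has maximum degree $O(1/\beta)$ and $O(1+\size(w)/\beta)$ edges.
\item Some weight-function $z$, supported on $O(\size(w)/\beta)$ edges of $S$, satisfies $z(e)\le w(e)+\beta$ for all $e$, $z(v)\le w(v)+\sigma\beta$ for all $v\in V$, and $\dist_{\sigma\beta}(w,z)\le\delta\size(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Run the sampler on $p=w/\beta-\lfloor w/\beta\rfloor$. Note that $\size(p)\le\size(w)/\beta$, and $p(v)\le1/\beta$ for $v\in V$. From each answer, delete edges at nodes of degree greater than $1/\beta+\sigma$ until there are no such nodes. This deletes at most $\eta\size(p)$ edges, so the trimmed answer satisfies the guarantees of a $(\sigma,4\eta)$-sampler.

Apply Lemma~\ref{lm:refresh} with $s=\size(p)$ to keep a recent trimmed answer $F$. The job empties and then refills the idle buffer, one edge at a time. Let $S$ consist of those edges of $\supp(w)$ that have weight at least $\beta$, or lie in one of the two buffers, or come first in the list storing $\supp(w)$. Each change to $w$ or to a buffer causes $O(1)$ changes to $S$. Part (1) follows.

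Put $z_0=\beta(\lfloor w/\beta\rfloor+F)$. Then $z_0-w=\beta(F-p)$, so Observation~\ref{ob:stale} gives $\dist_{\sigma\beta}(w,z_0)\le11\eta\size(w)$. It also gives $|\supp(z_0)|=O(\size(w)/\beta)$. At each node $v$ in turn, lower the weights of its edges until their sum is at most $w(v)+\sigma\beta$. Call the result $z$. The total decrease is at most $11\eta\size(w)$, so $\dist_{\sigma\beta}(w,z)\le44\eta\size(w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Apply Lemma~\ref{lm:sparse} with accuracy $\delta/8$ and the largest $\beta$ with $\sigma\beta\le\delta/8$. Parts (3)--(5) follow from the sampler with $\sigma=3$, and the alternative bounds follow from the other sampler.

\head{Part (1):} If $0<\size(w)<1$, a single edge of $S$ suffices. If $\size(w)\ge1$, then $\size(z)\ge(1-\delta/4)\size(w)$, and we take $h=z/(1+\delta/8)$.

\head{Part (2):} Let $C$ be the set of critical nodes. Fix a maximum matching of $G$, and let $M_0$ be the set of its edges that avoid $C$. Then $\mu(G)\le|C|+|M_0|$. The edges of $M_0$ have weight at least $\delta\ge\beta$, so $M_0\subseteq S$.

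Let $y$ be the restriction of $z/(1+\delta)$ to the edges that meet $C$. It is a fractional matching with all weights at most $2\delta$. Inside a set of $2t+1$ nodes, its weight is at most
\[
\min\{2\delta t(2t+1),\ t+1/2\}\le(1+2\delta)t.
\]
Here we use the first term if $4\delta t\le1$, and the second otherwise. By Edmonds' theorem, there is a random matching $N\subseteq S$ with marginals $y/(1+2\delta)$.

Suppose that $N$ has $a$ edges inside $C$ and $b$ edges with exactly one endpoint in $C$. Only the latter can meet $M_0$, and each meets at most one of its edges. Adding the other edges of $M_0$ to $N$ shows that
\[
\mu(S)\ge a+\max\{b,|M_0|\}\ge\tfrac12(2a+b+|M_0|).
\]
Now $2a+b$ is the number of nodes of $C$ covered by $N$. Its expectation is
\[
(1-O(\delta))\sum_{v\in C}z(v)\ge(1-O(\delta))|C|-\delta\size(w).
\]
The endpoints of a maximum matching cover all edges, so $\size(w)\le2\mu(G)$. Hence $2\mu(S)\ge(1-O(\delta))\mu(G)$.
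\end{proof}

\appendix
\section{Proof of Theorem~\ref{th:round}}

It suffices to obtain ratio $1-O(\delta)$ and then rescale $\delta$. We write $c(p)=\sum_e c(e)p(e)$.

\subsection{Maintaining a Matching Explicitly}

Lemma~\ref{lm:refresh} switches between two outputs at once. Following Solomon and Solomon~\cite{SS21}, we make the switch gradual.

\begin{lemma}\label{lm:morph}
Suppose that the job in Lemma~\ref{lm:refresh} outputs a matching of a dynamic graph with profits in $[1,R]$. In $O(\tau/\eta)$ worst-case time per update, we can explicitly maintain a matching of the current graph with profit at least $c(M')-2\eta Rs$. Here $M'$ is the output of the job for some snapshot that is at most $\eta s$ updates old.
\end{lemma}
\begin{proof}
We extend the job so that it transforms the previous output $M_1$ into the new output $M_2$. List the edges of $M_1\triangle M_2$ component by component, in order along each path or cycle. Give an edge the value $c(e)$ if it lies in $M_2$, and $-c(e)$ otherwise. Rotate the list cyclically so that it starts just after a prefix of minimum total value. Every prefix $P$ of the rotated list then has $c(M_1\triangle P)\ge\min\{c(M_1),c(M_2)\}$.

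In the original order, $P$ is a cyclic interval. So it separates at most four pairs of adjacent edges: one at each of its two ends, and the first and last edge of each cycle that contains such an end. Omitting at most four edges therefore makes $M_1\triangle P$ a matching. The job extends $P$ one edge at a time, in constant time per step.

An unfinished transformation is visible only in a phase with $T\ge1$. In such a phase $s\ge4/\eta$, so the four edges have profit at most $\eta Rs$. We also omit each edge as soon as it has been touched since its snapshot. There are at most $\eta s$ such edges.
\end{proof}

\subsection{Bipartite Graphs}

Here we need slack less than $1$. We use the ceiling invariant from the bitwise rounding of~\cite{BKSW24}. Define a \emph{$(\sigma,\eta)$-packer} like a sampler, except that its answer $F\subseteq\supp(p)$ must satisfy
\[
F(v)\le\lceil p(v)+\sigma\rceil\ \text{ for all }v\in V,\qquad
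(1-\eta)\size(p)-\sigma\le|F|\le\lceil\size(p)\rceil.
\]
The last inequality can always be enforced by discarding edges. A $(3,\eta)$-sampler gives a $(3,\eta)$-packer: we maintain the values $p(v)$ and trim each answer to the degree bounds. The number of trimmed edges is at most the contribution of $V$ to $\dist_3(p,F)$, and the term for $*$ bounds the remaining shortfall.

\begin{claim}\label{cl:packer}
In bipartite graphs, a $(\sigma,\eta_1)$-packer with update time $U$ gives a $(\sigma/2,\eta_1+4\eta)$-packer with update time $U+O(1/\eta)$.
\end{claim}
\begin{proof}
Write $2p=\lfloor2p\rfloor+r$, and run the given packer on $r$. By Lemma~\ref{lm:refresh}, keep an answer $F$ of age $t\le\eta\size(r)$. Separately, store $\lfloor2p\rfloor$ and the values $r(v)$.

A query first trims a copy of $F$ to the current bounds $\lceil r(v)+\sigma\rceil$. Since the snapshot, these bounds have dropped by at most $2t$ in total, $\size(r)$ has grown by at most $t$, and at most $t$ edges have been removed. So the trimmed set $F'$ has at least $(1-\eta_1-4\eta)\size(r)-\sigma$ edges.

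The multigraph $\lfloor2p\rfloor+F'$ has multiplicities at most two and degrees at most $\lceil2p(v)+\sigma\rceil$. It has at least $2(1-\eta_1-4\eta)\size(p)-\sigma$ edges. Return the larger half given by Lemma~\ref{lm:split}. Its degrees are at most $\lceil\lceil2p(v)+\sigma\rceil/2\rceil=\lceil p(v)+\sigma/2\rceil$. The query takes $O(1+\size(p))$ time and does not read the memory of the given packer.
\end{proof}

Start with a $(3,\delta)$-packer, and apply Claim~\ref{cl:packer} $L=\lceil\log(3/\delta)\rceil$ times with $\eta=\Theta(\delta/L)$. We get a $(\delta,O(\delta))$-packer with update time $O(\delta^{-1}\log^2\delta^{-1})$. Run it on $p=(1-\delta)w$. All degree bounds are now $1$, so an answer is a matching of size at least $(1-O(\delta))\size(w)-\delta$. If $0<\size(w)<1$, we use any one edge of $\supp(w)$ instead. Lemma~\ref{lm:morph} with $s=\size(w)$, $\tau=R=1$ and $\eta=\delta$ proves part (1).

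\subsection{General Graphs}

\begin{claim}\label{cl:polytope}
Let $w$ lie in the matching polytope. If $0\le z(e)\le w(e)+\delta^2$ for all $e$, and $z(v)\le1+O(\delta)$ for all $v\in V$, then $z/(1+O(\delta))$ lies in the matching polytope.
\end{claim}
\begin{proof}
Consider a set of $2t+1$ nodes. If $2t+1\le1/\delta$, the weight of $z$ inside it is at most $t+\delta^2t(2t+1)\le(1+\delta)t$. Otherwise it is at most $(1+O(\delta))(t+1/2)=(1+O(\delta))t$.
\end{proof}

Apply Lemma~\ref{lm:sparse} with $\sigma=3$ and $\beta=\delta^2$. Then $\mu(S)\ge(1-O(\delta))\size(w)$. This follows from Claim~\ref{cl:polytope} if $\size(w)\ge1$, and from $S\neq\emptyset$ if $0<\size(w)<1$. A matching of size at least $(1-\delta)\mu(S)$ can be found deterministically in $O(|S|/\delta)=O(\delta^{-3}(1+\size(w)))$ time~\cite{MV80,GT91}. Lemma~\ref{lm:morph} with $s=\size(w)$, $\tau=\delta^{-3}$, $R=1$ and $\eta=\delta$ proves part (2).

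\subsection{General Graphs with Profits}

Let $\nu(H)$ be the maximum profit of a matching in $H$. Round every profit down to its leading $1+\log(1/\delta)$ binary digits, which loses a factor of at most $1-\delta$. There are now $O(1/\delta)$ possible profits in any range $[x,2x]$. In particular, the possible profits up to $x$ have sum $O(x/\delta)$.

\head{Step I (Sparsifying):} For each profit $i$, let $w_i$ be the restriction of $w$ to the edges of profit $i$. Apply Lemma~\ref{lm:sparse} to each $w_i$, with $\sigma=3$ and $\beta=\delta^3$. Let $S$ be the union of the resulting subgraphs.

\begin{claim}
$\nu(S)\ge(1-O(\delta))\,c(w)$.
\end{claim}
\begin{proof}
Let $z_i$ be the function that Lemma~\ref{lm:sparse} gives for $w_i$, and put $z=\sum_i z_i$. Let $c_{\max}$ be the largest profit in $\supp(w)$. Then $S$ has an edge of this profit, so $c_{\max}\le\nu(S)$. Since $\size(z_i)\ge(1-\delta)\size(w_i)-3\beta$, we get
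\[
c(z)\ge(1-\delta)c(w)-O(\beta c_{\max}/\delta)\ge(1-\delta)c(w)-O(\delta)\nu(S).
\]
Let $c_v$ be the largest profit of an edge of $\supp(z)$ at $v$, or $0$ if there is none. Then $\sum_v c_v\le2\sum_i i\,|\supp(z_i)|=O(c(w)/\beta)$. At every node $v$, delete from $z$ the edges of profit less than $\delta\beta c_v$. The loss at $v$ is at most
\[
\sum_{i<\delta\beta c_v}i\,(w_i(v)+3\beta)=O(\delta\beta c_v),
\]
so the total loss is $O(\delta)c(w)$. Only $O(\delta^{-1}\log\delta^{-1})$ different profits remain at each node. Hence every node now has weight at most $1+O(\beta\delta^{-1}\log\delta^{-1})=1+O(\delta)$, and Claim~\ref{cl:polytope} applies.
\end{proof}

It remains to maintain a near-optimal matching in $S$. We use the overlapping profit ranges and the reduction to degree two of Bernstein et al.~\cite{BCDLST25}. Their time bounds are amortized, so we give the details.

\head{Step II (Solving each window):} The \emph{level} of an edge is $\lfloor\log_{1/\delta}c(e)\rfloor$. For $j\ge0$, the \emph{window} $S_j$ consists of the edges of $S$ with levels $3j-1,\dots,3j+3$. Each edge lies in at most two windows. A window has maximum degree at most some $\Delta=\delta^{-O(1)}$, and after scaling its profits lie in $[1,R]$ with $R=\delta^{-5}$.

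Apply Lemma~\ref{lm:morph} to $S_j$, with $\eta=\delta$ and $s=|S_j|/(2\Delta R)\le\nu(S_j)/R$. The job is the deterministic algorithm of Duan and Pettie~\cite{DP14}, which finds a matching of profit at least $(1-\delta)\nu(S_j)$ in $O(|S_j|\delta^{-1}\log\delta^{-1})$ time. An update to $S_j$ changes $\nu(S_j)$ by at most $R$. So we maintain a matching $N_j\subseteq S_j$ with $c(N_j)\ge(1-O(\delta))\nu(S_j)$, in $\delta^{-O(1)}$ worst-case time.

\head{Step III (Combining the windows):} Keep an edge of $N_j$ if it meets no edge of $N_{j+2},N_{j+4},\dots$. The kept edges form two matchings, one for each parity of $j$. Let $H$ be their union. For each node and each parity, we store an $O(\log n)$-bit mask of the indices $j$ for which $N_j$ covers the node. Its highest set bit can be found in constant time. Hence each change to an $N_j$ causes $O(1)$ changes to $H$, found in constant time.

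\begin{claim}
$\nu(H)\ge(1-O(\delta))\,\nu(S)$.
\end{claim}
\begin{proof}
The edges of $N_{j-2},N_{j-4},\dots$ that meet a given $e\in N_j$ have total profit $O(\delta)c(e)$. So only an $O(\delta)$ fraction of $\sum_j c(N_j)$ is discarded. As the rest forms two matchings, $\sum_j\nu(S_j)=O(\nu(S))$, and the discarded profit is $O(\delta)\nu(S)$. It is therefore enough to find a near-optimal matching in $\bigcup_jN_j$. This is a form of the composition lemma of~\cite{BCDLST25}.

Start with an optimal matching $M$ of $S$, and process the indices $j$ in decreasing order. In step $j$, call an edge of $M$ \emph{high} if its level is at least $3j+4$, \emph{low} if its level is at most $3j-2$, and \emph{central} if its level lies in $[3j,3j+2]$. Consider the paths and cycles of $(M\cap S_j)\triangle N_j$. A node covered by a high or low edge can occur in them only as the end of a path.

For each path end covered by a high edge, delete from $M$ the nearest central edge on that path, if there is one. After these deletions, no component with a central edge meets a high edge. In every component that has a central edge, replace the edges of $M$ by those of $N_j$, and delete the low edges at its ends. Then $M$ is again a matching. By induction, all its edges of level at least $3j$ lie in $\bigcup_{j'\ge j}N_{j'}$.

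The opposite replacement turns $N_j$ into another matching of $S_j$. So the replacement loses at most $\nu(S_j)-c(N_j)=O(\delta)\nu(S_j)$. A low edge has at most $\delta$ times the profit of a central edge, so the deleted low edges have profit at most $2\delta\nu(S_j)$. Charge each deleted central edge to the high edge that caused its deletion. A high edge $e$ is charged at most $2\delta^{-(3j+3)}$ in step $j$, which sums to $O(\delta)c(e)$ over all steps in which it is high. It also stays in $M$ until the end. The total loss is thus $O(\delta)\nu(S)$.
\end{proof}

\head{Step IV (Paths and cycles):} The graph $H$ has maximum degree two. We partition each component with at least $1/\delta$ edges into segments of between $1/\delta$ and $2/\delta$ consecutive edges. After a change to $H$, merging and recutting $O(1)$ nearby segments and small components restores this partition in $O(1/\delta)$ time. Ignore a least profitable edge of each segment. This loses at most $\delta c(H)\le2\delta\nu(H)$. The remaining components have $O(1/\delta)$ edges each, and only $O(1)$ of them change. We solve these exactly by dynamic programming in $O(1/\delta)$ time.

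Each of the four steps spends $\delta^{-O(1)}$ worst-case time per change to its input. This proves part (3). \qed

\section{Proof of Theorem~\ref{th:random}}

When an edge leaves $\supp(w)$, we remove it from $M$. An update then increases $(1-\delta)\size(w)-|M|$ by at most $1$. So one augmenting path restores the guarantee whenever it fails. In that case $g=\size(w)-|M|$ exceeds $\delta\size(w)$.

As in~\cite{GKK13}, we find the path by a random walk on an Eulerian digraph. Add two nodes $a$ and $b$. The arcs are as follows, where $u$ denotes a left node, $v$ denotes a right node, and $M(v)$ is the partner of $v$.
\[
\begin{array}{lll@{\qquad\qquad}lll}
\text{arc}&\text{weight}&\text{present if}&\text{arc}&\text{weight}&\text{present if}\\ \hline
u\to v&w(u,v)&\text{always}&v\to M(v)&1&v\text{ is matched}\\
a\to u&w(u)&u\text{ is free}&u\to a&1-w(u)&u\text{ is matched}\\
v\to b&w(v)&v\text{ is free}&b\to v&1-w(v)&v\text{ is matched}\\
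b\to a&g&\text{always}&&&
\end{array}
\]
At every node, the incoming and outgoing weights are equal. The total weight is at most $7\size(w)$. Consider the walk that starts at $a$ and chooses outgoing arcs in proportion to their weights. On the component of $a$, the stationary frequency of an arc is proportional to its weight. So the expected return time of the arc $b\to a$ is at most $7\size(w)/g<7/\delta$. In particular, the walk reaches $b$ within $7/\delta$ expected steps. Erasing its loops gives a simple path from $a$ to $b$, whose interior is an augmenting path for $M$ in $\supp(w)$.

A distribution with polynomially bounded integer weights can be maintained with constant update time and constant expected sampling time~\cite{HMM93}. We keep one for the outgoing arcs of each node. An update to $w$, or a change of one edge of $M$, alters $O(1)$ arcs. Each walk uses fresh random bits. Hence the expected time of an update is $O(1/\delta)$, conditioned on the entire past. \qed

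\end{document}
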